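\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fc}{\mathfrak{c}}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[The $N$-Body Problem]{Optimal Regularization, Reduction and Blow-Up of the $N$-Body Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the Newtonian $N$-body problem in $\R^d$, with arbitrary $N\ge3$, $d\ge1$ and positive masses, we construct a complete, rotation-invariant flow on a manifold with corners. Every binary collision is regularized, however many pairs collide at once, and every collision of three or more bodies is blown up. The flow is real-analytic for $N=3$. For $N\ge4$ it is of class $C^{8/3}$, and this exponent cannot be improved. This extends the theorem of Moeckel and Montgomery on three bodies in the plane, and proves the conjecture of Mart\'inez and Sim\'o on simultaneous binary collisions for any number of bodies in any dimension.
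\end{abstract}

\maketitle

\section{Introduction and History}

Collisions make the flow of the $N$-body problem incomplete. There are two classical remedies. A collision of two bodies can be regularized, so that orbits pass through it. A collision of three or more can be blown up, so that it becomes an invariant boundary which orbits need infinite time to reach. For three bodies in the plane, Moeckel and Montgomery \cite{MM} combined both remedies with the reduction of symmetries. They obtained a complete real-analytic flow on a five-dimensional manifold with boundary.

Here we carry out this program for $N\ge3$ bodies in $\R^d$, with no restriction on $N$, $d$ or the masses. The outcome is a complete flow on a manifold with corners (Theorem~\ref{th_main}), which can be reduced by rotations (Theorem~\ref{th_reduced}). All binary collisions lie in the interior, including those of several pairs at the same instant. Each collision pattern containing a cluster of three or more bodies gives a boundary face. For $N=3$ the flow is analytic in every dimension. For $N\ge4$ it is of class $C^{8/3}$, meaning that its second derivatives are locally H\"older with exponent $2/3$. No regularization can do better (Theorem~\ref{th_sharp}), and for $d\le3$ this remains true on every level of energy and angular momentum.

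Levi-Civita \cite{LC} regularized an isolated binary collision in the plane, and Moser \cite{Moser} treated the Kepler problem in all dimensions. Heggie \cite{Heggie} transformed all pairs of an $N$-body system at once, but his time change stops the flow at a simultaneous collision. Knauf \cite[Theorem~5.1]{Knauf} regularized the $n$-center problem without changing time, using the time since pericenter as a coordinate. We borrow his coordinates, and his idea of completing the phase space along the flow.

Simultaneous binary collisions have their own history. Sim\'o and Lacomba \cite{SL} showed that orbits can be continued through them with continuous dependence on initial conditions. Regularity $C^1$ was obtained in \cite{ElBialy, MS1}. On numerical evidence, Mart\'inez and Sim\'o \cite{MS1} conjectured that the exact regularity is $C^{8/3}$. They proved this for the collinear four-body problem and some symmetric subproblems \cite{MS2}. Duignan and Dullin gave a geometric proof in the collinear case \cite{DD1}, tracing the loss of smoothness to the lowest order term coupling the two binaries. They then settled the planar four-body problem \cite{DD2}, which is the strongest earlier result we know. The case $N>4$ is listed as open in \cite{DD1}. We know of no earlier $C^{8/3}$ theorem for that case or for the general spatial problem.

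The blow-up of total collision is due to McGehee \cite{McGehee}. For partial collisions see \cite{Sperling} and the recent work of Duignan and Quaschner \cite{DQ}. Knauf and Montgomery \cite{KM} compactified the $N$-body energy surfaces as manifolds with corners carrying a $C^1$ flow. They blow up the binary collisions too, so orbits do not pass through them. Our iterated blow-up of the configurations is of the same kind as theirs. Unlike \cite{KM} we add no boundary at infinity, and unlike \cite{MM} we work with charts rather than one global formula.

We begin with Kepler coordinates and then prove the main estimate, which uses no normal forms. Each binary is differentiated with respect to initial conditions at a fixed reading of its own clock. If two binaries collide at times $t_i$ and $t_j$, one integration by parts reduces their effect on third derivatives to
$$\int |t-t_i|^{-2/3}|t-t_j|^{-2/3}\,dt = \mathrm{const}\,|t_i-t_j|^{-1/3}.$$
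This gives the exponent $8/3$, and the positivity of the integrand shows that it is sharp. Next we build the regularized phase space. Finally we attach the boundary and reduce by rotations.

We use freely that $C^{8/3}$ maps are closed under composition and satisfy the inverse and implicit function theorems.

\section{Kepler Coordinates}\label{sec_kepler}

\subsection{Time since pericenter}
Consider the Kepler problem $\ddot x=-\kappa x/|x|^3$ in $\R^d$, with $v=\dot x$ and with the energy $h=\frac12|v|^2-\kappa/|x|$ in a bounded interval. In a small ball the second derivative of $|x|^2$ is $4h+2\kappa/|x|>0$. So each arc of an orbit in this ball has a single pericenter or a collision. At a pericenter, $x=r_0e$ and $v=\ell/r_0$, where
$$|e|=1,\qquad \ell\cdot e=0,\qquad r_0=\frac{|\ell|^2}{\kappa+\sqrt{\kappa^2+2h|\ell|^2}}.$$
Put $g_n=\sum_{m\ge0}(2h)^m\sigma^{n+2m}/(n+2m)!$. The classical solution in the universal anomaly $\sigma$ gives the position $X$, the distance $r=|X|$ and the time $\tau$ since pericenter:
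\begin{equation}\label{eq_kepler}
X=(r_0-\kappa g_2)e+g_1\ell,\qquad r=r_0g_0+\kappa g_2,\qquad \tau=r_0g_1+\kappa g_3 .
\end{equation}
We have $\p\tau/\p\sigma=r$. For $\ell=0$ these formulas describe a collision followed by a bounce.

Thus $\tau$ and $a=(h,e,\ell)\in\R\times T^*S^{d-1}$ are analytic coordinates for the states with $|x|$ small and nonzero. We adjoin the \emph{collision points} $\tau=0$, $\ell=0$. The Kepler vector field is $\p_\tau$. On the pericenter section $v\cdot dx=\ell\cdot de$, so the symplectic form is $d\tau\wedge dh+de\wedge d\ell$. Derivatives in $e,\ell$ will refer to local canonical coordinates on $T^*S^{d-1}$.

\begin{lemma}\label{lem_kepler}
Near a collision point, with $\rho=r^{1/2}$, we have $|\tau|\le C\rho^3\le C'(|\tau|+|\ell|^3)$ and
$$|\p_\tau^m\p_a^nX|+|\p_\tau^m\p_a^nr|\le C_{mn}\,\rho^{2-3m-n}.$$
\end{lemma}
\begin{proof}
By (\ref{eq_kepler}), $r\asymp\sigma^2+|\ell|^2$ and $|\tau|\asymp|\sigma|r$. This gives the first claim. Say that $g/r^n$ has order $p$ if $g(\sigma,a)$ is analytic and vanishes to order $p+2n$ on $\{\sigma=0,\ell=0\}$. Such a function is $O(\rho^p)$. The functions $X$ and $r$ have order $2$, and $\tau$ has order $3$. Therefore $\p_\tau=r^{-1}\p_\sigma$ lowers the order by at most $3$, and
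$$\p_a|_\tau=\p_a|_\sigma-(\p_a|_\sigma\tau)\,r^{-1}\p_\sigma$$
lowers it by at most $1$.
\end{proof}

\subsection{Tidal perturbations}
Now couple $k$ Kepler problems to each other and to further variables $y$:
\begin{equation}\label{eq_system}
\ddot x_j=-\kappa_j\frac{x_j}{|x_j|^3}+f_j(x,y)\quad(1\le j\le k),\qquad \dot y=f_0(x,y).
\end{equation}
Here $f_0,\dots,f_k$ are analytic near $x=0$, $y=y^*$. We call the system \emph{tidal} if, for each $l\ge1$,
\begin{equation}\label{eq_tidal}
f_l=0\quad\text{and}\quad \p f_j/\p x_l=0\ \ (0\le j\le k,\ j\ne l)\qquad\text{whenever } x_l=0 .
\end{equation}

Give the $j$th binary Kepler coordinates $z_j=(\tau_j,a_j)$, and write $z=(z_1,\dots,z_k,y)$. The field $\p/\p v^\alpha$ is the Hamiltonian field of $-X^\alpha$. So (\ref{eq_system}) becomes $\dot z=Z(z)$, where
\begin{equation}\label{eq_Z}
\begin{aligned}
\dot\tau_j&=1-f_j\cdot\p_hX_j, &\qquad \dot h_j&=f_j\cdot\p_\tau X_j,\\
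\dot e_j&=-f_j\cdot\p_\ell X_j, &\qquad \dot\ell_j&=f_j\cdot\p_eX_j,\qquad\quad \dot y=f_0 .
\end{aligned}
\end{equation}
We work near a point $z^*$ at which all $k$ binaries collide.

It is convenient to smooth these equations. Let $\chi$ be a smooth function equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. For small $\nu>0$, replace every $X_j$ in (\ref{eq_Z}), including the arguments of the $f_j$, by $X_j^\nu=\chi(r_j/\nu^2)X_j$. This gives a smooth field $Z^\nu$. From now on put
$$\rho_j=r_j^{1/2}+\nu .$$
Then $X_j^\nu$ satisfies the derivative bounds of Lemma~\ref{lem_kepler} uniformly in $\nu$. We treat $y$ as a binary number $0$, by setting $\tau_0=t$, $a_0=y$ and $\rho_0=1$. Nothing in the equations depends on $\tau_0$.

For a partial derivative $\p^\alpha$, let $|\alpha|_l$ be three times the number of $\tau_l$-derivatives plus the number of $a_l$-derivatives. Write $F\in\cS_i^p$ if, for all $\alpha$ and uniformly in $\nu$,
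\begin{equation}\label{eq_class}
|\p^\alpha F|\le C_\alpha\,\rho_i^{\,p-|\alpha|_i}\prod_{l\ne i,\ |\alpha|_l>0}\rho_l^{\,4-|\alpha|_l}.
\end{equation}
We shrink the neighborhood so that all $\rho_l\le1$. Then $\cS_i^p\cdot\cS_i^q\subset\cS_i^{p+q}$.

\begin{lemma}\label{lem_class}
For a tidal system, the components of $Z^\nu$ satisfy $\dot\tau_i-1\in\cS_i^3$ and $\dot a_i\in\cS_i^1$ for $0\le i\le k$. The field $Z$ extends continuously to the collision points, and $Z^\nu\to Z$ uniformly.
\end{lemma}
\begin{proof}
We show that $f_i\in\cS_i^2$. By the chain rule, $\p^\alpha f_i$ is a sum of terms, each consisting of a derivative of $f_i$, of some order $\beta_l$ in $x_l$, times $\beta_l$ derivatives of $X_l^\nu$ for each $l\ge1$. Here $\beta_l\ge1$ exactly when $|\alpha|_l>0$. The factors from $X_l^\nu$ contribute $O(\rho_l^{2\beta_l-|\alpha|_l})$.

By (\ref{eq_tidal}), the derivative of $f_i$ vanishes on $\{x_l=0\}$ if $l\ne i$ and $\beta_l=1$, and also if $l=i$ and $\beta_i=0$. By Taylor's theorem it is bounded by a constant times the product of the corresponding $|X_l^\nu|\le\rho_l^2$. This proves the claim.

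Since $\p_\tau X_i^\nu\in\cS_i^{-1}$ and $\p_aX_i^\nu\in\cS_i^1$, the first statement follows. In particular $\dot z_i=(1,0)+O(\rho_i)$ for $i\ge1$, and the same holds for $\nu=0$. Together with $|X_l^\nu-X_l|\le C\nu^2$, this gives the continuity and the uniform convergence.
\end{proof}

Shrinking the neighborhood again, we may assume $\frac12\le\dot\tau_i\le\frac32$.

\section{Passage through Binary Collisions}\label{sec_passage}

\begin{theorem}\label{th_local}
For a tidal system, the solutions of $\dot z=Z(z)$ near $z^*$ are unique and form a Lipschitz local flow $\phi_t$. For all small $\e>0$, the map $\phi_{2\e}$ is of class $C^{8/3}$ near $z^-=\phi_{-\e}(z^*)$. It is analytic if $k=1$.
\end{theorem}

The proof occupies this section. We estimate the solutions $z(t,\lambda)$ of $Z^\nu$ with $z(0,\lambda)=\lambda$. Constants $C$, and those implied by $O(\cdot)$, are independent of $\nu$, $\lambda$ and $\e$. Constants $C_\e$, and those implied by $O_\e(\cdot)$, may also depend on $\e$.

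\subsection{A clock for each binary}
For $0\le i\le k$ we can use $\tau_i$ as the independent variable for $u_i=(t,a_i)$:
$$\frac{du_i}{d\tau_i}=G_i(z)=\frac{(1,\dot a_i)}{\dot\tau_i}.$$
By Lemma~\ref{lem_class} and the chain rule, $G_i-(1,0)\in\cS_i^1$.

Let $D_i$ denote differentiation in $\lambda$ with $\tau_i$ held fixed. Thus $D=D_0$ is differentiation at fixed $t$. For a function $\psi(t,\lambda)$, let $\p^n\psi$ denote all its derivatives of order $n$ in $(t,\lambda)$. Put
$$Y_n=\sum_{i=0}^k|D_i^nu_i|,\qquad w=\sum_{j=0}^k\rho_j^{-2}.$$
Since $\rho_j^3\ge|\tau_j|/C$ and $\dot\tau_j\ge\frac12$ for $j\ge1$, we have $\int w\,dt\le C$. The variational equations are
\begin{equation}\label{eq_var}
\frac{d}{dt}D_i^nu_i=\dot\tau_i\,D_i^n(G_i\circ z).
\end{equation}
The advantage of this form is that no $\tau_i$-derivative of $G_i$ occurs when the right side is expanded.

We also need to change clocks. By the chain rule, $D_i^n\psi$ equals $D^n\psi+\dot\psi\,D_i^nt$ plus terms containing a factor $\p^l\dot\psi$ with $1\le l<n$ and factors $D_i^mt$ with $m<n$. Take $\psi=\tau_j$ or $a_j$, and compare this formula for $i$ and for $j$. Using $D_j\tau_j=0$ and $|\dot\psi|\le C$, we get
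\begin{equation}\label{eq_change}
|D_i^n\psi|\le CY_n+C_\e\sum_{l=1}^{n-1}|\p^l\dot\psi|,\qquad\text{provided }Y_1,\dots,Y_{n-1}\le C_\e .
\end{equation}
For $n\ge2$ the same bound holds for $\p^n\psi$, since each such derivative is either part of $D^n\psi$ or part of $\p^{n-1}\dot\psi$.

\subsection{First and second derivatives}
At $t=0$ we have $D_it=-D\tau_i/\dot\tau_i$, so $Y_1(0)\le C$. All first partials of $G_i$ other than $\p_{\tau_i}G_i$ are bounded. So (\ref{eq_var}), (\ref{eq_change}) and Gronwall's inequality give $Y_1\le C$. With Lemma~\ref{lem_class} this yields
\begin{equation}\label{eq_first}
|\p z|+|D_iz|\le C,\qquad |\p\dot\tau_j|\le C,\qquad |\p\dot a_j|\le C\rho_j^{-2}.
\end{equation}
This holds for all $\lambda$ in a fixed ball around $z^*$ and for short times of either sign.

A subsequence of the flows of $Z^\nu$ therefore converges to a Lipschitz local flow $\phi_t$ whose orbits solve $\dot z=Z(z)$. If $z(t)$ is any solution, then
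$$|\phi_{-t-s}(z(t+s))-\phi_{-t}(z(t))|\le C|z(t+s)-\phi_s(z(t))|=o(s).$$
So $\phi_{-t}(z(t))$ is constant. This proves uniqueness, and shows that the whole family of flows converges.

From now on $0\le t\le2\e$, the point $\lambda$ lies in a small neighborhood of $z^-$, and $\nu$ is small depending on $\e$. For $j\ge1$ we then have $\tau_j,\ell_j=O(\e)$, hence $\dot\tau_j=1+O(\e)$. Each $\tau_j$ vanishes at a single time $t_j(\lambda)$, close to $\e$. At $t=0$ and $t=2\e$ all $\rho_j$ are bounded below in terms of $\e$. In particular $Y_2(0),Y_3(0)\le C_\e$.

For $n=2$, (\ref{eq_change}) and (\ref{eq_first}) give
$$|D_i^2\tau_j|\le CY_2+C_\e,\qquad |D_i^2a_j|\le CY_2+C_\e\rho_j^{-2}.$$
By (\ref{eq_class}), the second partials of $G_i$ not involving $\tau_i$ are $O(w)$, and $\p_{a_j}G_i=O(\rho_j^3)$ for $j\ne i$. Hence $|D_i^2(G_i\circ z)|\le CY_2+C_\e w$, and Gronwall's inequality gives $Y_2\le C_\e$. Thus
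\begin{equation}\label{eq_second}
|\p^2\tau_j|+|D_i^2\tau_j|+|D_i^2a_i|\le C_\e,\qquad |\p^2a_j|+|D_i^2a_j|\le C_\e\rho_j^{-2}.
\end{equation}

For $F\in\cS_j^p$ with $p\ge0$, the chain rule and (\ref{eq_second}) give $|\p^2(F\circ z)|\le C_\e(\rho_j^{p-6}+w)$. Apply this to $\dot\tau_j-1$ and $\dot a_j$. Then (\ref{eq_change}) yields
\begin{equation}\label{eq_third}
|D_i^3\tau_j|\le CY_3+C_\e(\rho_j^{-3}+w),\qquad |D_i^3a_j|\le CY_3+C_\e(\rho_j^{-5}+w).
\end{equation}

\subsection{Third derivatives}
Put $\Lambda=\sum_{1\le i<j\le k}|t_i-t_j|^{-1/3}$.

\begin{lemma}\label{lem_third}
There are functions $B_i,F_i$ with $|B_i|\le C_\e w$ and $|F_i|\le CY_3+C_\e w$ such that
\begin{equation}\label{eq_key}
\frac{d}{dt}\bigl(D_i^3u_i-B_i\bigr)=-\sum_{j\ge1,\ j\ne i}\frac{\dot\tau_i^2}{\dot\tau_j}\,(D_i\tau_j)^3\,\p_{\tau_i}\p_{\tau_j}^2G_i+F_i .
\end{equation}
Consequently
\begin{equation}\label{eq_Y3}
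Y_3\le C_\e w+C\Lambda,\qquad \int_0^{2\e}Y_3\,dt\le C_\e+C\e\Lambda .
\end{equation}
\end{lemma}
\begin{proof}
Write $G=G_i$, let $j$ denote an index different from $i$, and expand $D_i^3(G\circ z)$.

The first partials of $G$ satisfy $\p_{a_i}G=O(1)$, $\p_{\tau_j}G=O(\rho_j)$ and $\p_{a_j}G=O(\rho_j^3)$. By (\ref{eq_third}), the terms containing them are bounded by $CY_3+C_\e w$.

The second partials which occur are $O(w)$, and those involving some $a_j$ are bounded. By (\ref{eq_first}) and (\ref{eq_second}), the terms containing them are bounded by $C_\e w$.

By (\ref{eq_class}), the third partials which occur are $O(w)$, with two exceptions: $\p_{\tau_j}^3G$ and $\p_{\tau_j}^2\p_{a_j}G$ for $j\ge1$. Their contributions to (\ref{eq_var}) have the form $c\,\dot\tau_j\,\p_{\tau_j}g$, where
\begin{align*}
\text{(I)}\quad g&=\p_{\tau_j}^2G, & c&=\dot\tau_i\dot\tau_j^{-1}(D_i\tau_j)^3,\\
\text{(II)}\quad g&=\p_{\tau_j}\p_{a_j}G, & c&=3\dot\tau_i\dot\tau_j^{-1}(D_i\tau_j)^2D_ia_j .
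\end{align*}
The products here are symmetrized tensor products. In both cases $c$ is bounded. We estimate $\dot c$ from (\ref{eq_first}) and the identity $\frac{d}{dt}D_i\psi=\dot\tau_iD_i(\dot\psi/\dot\tau_i)$. In case (I), $g=O(\rho_j^{-2})$ and $\dot c=O(1)$. In case (II), $g=O(1)$ and $\dot c=O(\rho_j^{-2})$. So $cg$ and $\dot cg$ are $O(w)$ in both cases.

Next, along the solution,
$$\frac{d}{dt}g=\dot\tau_j\p_{\tau_j}g+\dot\tau_i\p_{\tau_i}g+O(\rho_j^{-2}).$$
Indeed, $\dot a_j\p_{a_j}g=O(\rho_j\cdot\rho_j^{-3})$, and the remaining partials of $g$ are $O(\rho_j^{-2})$. Therefore
$$c\,\dot\tau_j\,\p_{\tau_j}g=\frac{d}{dt}(cg)-c\,\dot\tau_i\,\p_{\tau_i}g+O(w).$$
In case (II), $\p_{\tau_i}g=O(\rho_i^{-2})=O(w)$. In case (I), the middle term is the one displayed in (\ref{eq_key}). Taking $B_i$ to be the sum of the terms $cg$ proves (\ref{eq_key}).

The sum in (\ref{eq_key}) vanishes for $i=0$. For $i\ge1$ its terms are bounded by
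$$C\rho_i^{-2}\rho_j^{-2}\le C|t-t_i|^{-2/3}|t-t_j|^{-2/3},$$
whose integral over $\R$ is a constant times $|t_i-t_j|^{-1/3}$. Hence
$$Y_3(t)\le C_\e w(t)+C\Lambda+C\int_0^tY_3,$$
and Gronwall's inequality gives (\ref{eq_Y3}).
\end{proof}

\subsection{The H\"older estimate}
Let $\phi^\nu$ be the time $2\e$ map of $Z^\nu$. By (\ref{eq_first})--(\ref{eq_third}) and (\ref{eq_Y3}), its first two derivatives are bounded by $C_\e$, and
$$|D^3\phi^\nu|\le C_\e(1+\Lambda).$$
The time derivative of $D_it$ is bounded, so throughout the time interval
\begin{equation}\label{eq_Dt}
D_it=-d\tau_i+O(\e),\qquad i\ge1,
\end{equation}
where $d\tau_i$ is the coordinate differential at $\lambda$. At $t=t_i$ the left side is the differential of $t_i(\lambda)$.

Choose a basis of the coordinate space such that $d\tau_i\ne d\tau_j$ on every basis vector, for all $1\le i<j\le k$. For small $\e$, each $t_i-t_j$ has derivative bounded away from zero along the lines in these directions. So the integral of $\Lambda$ over a segment of length $L$ in one of these directions is at most $CL^{2/3}$. It follows that $D^2\phi^\nu$ is $\frac23$-H\"older, uniformly in $\nu$, on a small parallelepiped around $z^-$ with these edge directions. By the Arzel\`a--Ascoli theorem, $\phi^\nu\to\phi_{2\e}$ in $C^2$, and the limit is $C^{8/3}$.

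Finally let $k=1$, and use the coordinates $(\sigma,a,y)$. The symplectic form $d\tau\wedge dh+de\wedge d\ell$ is analytic with Pfaffian $\pm r$, so $r$ times its inverse is analytic. Hence $rZ$ is analytic. It equals $\p_\sigma$ at the collision points. The time $t$ is the integral of $r$ along its orbits, and $r>0$ at both ends. So $\phi_{2\e}$ is analytic by the implicit function theorem. This completes the proof of Theorem~\ref{th_local}. \qed

\section{The Regularized Phase Space}\label{sec_phase}

\subsection{Adjoining the binary collisions}
We eliminate translations by working in
$$E=\Bigl\{q\in(\R^d)^N:\sum m_aq_a=0\Bigr\},$$
with the mass inner product. Newton's equations, the energy and the angular momentum are
$$\ddot q=\nabla U,\qquad H=\tfrac12|v|^2-U,\qquad J=\sum m_a\,q_a\wedge v_a,$$
where $v=\dot q$ and $U=\sum_{a<b}m_am_b/|q_a-q_b|$. Let $P_0$ be the set of states $(q,v)$ without collisions. The group $O(d)$ acts on $P_0$. So does the scaling $(q,v)\mapsto(cq,c^{-1/2}v)$, which multiplies time by $c^{3/2}$. Let $\diam_3q$ be the least diameter of a set of three of the bodies.

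Suppose that $k$ disjoint pairs, and no other bodies, coincide at some configuration. For the $j$th pair $\{a,b\}$ put $x_j=q_a-q_b$, $\kappa_j=m_a+m_b$ and $\bar m_j=m_am_b/\kappa_j$. Let $y$ consist of the positions and velocities of the centers of mass of the pairs and of the remaining bodies. Then
$$U=\sum_j\bar m_j\kappa_j/|x_j|+U',$$
with $U'$ analytic near this configuration. When $x_j=0$ the two members of the pair feel the same external field, so $\p U'/\p x_j=0$. Since $f_j=\bar m_j^{-1}\p U'/\p x_j$, equality of mixed partials shows that Newton's equations are tidal.

Define $P$ by adjoining to $P_0$ the collision points of all these systems. Such a point is specified by a set of disjoint pairs, a value $(h_j,e_j)$ for each pair, and a state $y$ in which the centers of mass and the remaining bodies are all distinct. Kepler coordinates give charts, with analytic changes of coordinates. The configuration $q$ is continuous on $P$, and two points over the same $q$ lie in a common chart, so $P$ is Hausdorff. The functions $H$ and $J$ and both group actions extend continuously.

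By Theorem~\ref{th_local}, Newton's flow extends to a continuous local flow $\phi_t$ on $P$. The collision times on an orbit are isolated, because $\dot\tau_j>0$. We now replace the Kepler atlas by the \emph{flow atlas}. Its charts are the maps $\phi_{-\e}$, restricted to open sets which they carry into $P_0$.

\begin{theorem}\label{th_P}
The flow atlas makes $P$ a $C^{8/3}$ manifold, containing $P_0$ with its usual structure as an open dense set. The flow $\phi_t$, the integrals $H,J$, and the actions of rotations and scalings are $C^{8/3}$. All of these are analytic if $N=3$. If an orbit cannot be continued beyond a finite time $t^*$, then $\liminf_{t\to t^*}\diam_3q(t)=0$.
\end{theorem}

In particular, every solution which tends to a configuration with only binary collisions is continued through it, with no change of time.

\begin{proof}
A change of chart is a map $\phi_t$ between points of $P_0$. It is a composition of finitely many maps from Theorem~\ref{th_local} and analytic maps, so it is $C^{8/3}$. For $N=3$ only $k=1$ occurs, so it is analytic. In a chart, the short time flow and the integrals are those of $P_0$. The group actions commute with the flow, up to a constant factor in time. So in charts they too are compositions of such maps.

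Now suppose that $\diam_3q\ge c>0$ on $[0,t^*)$. Call a pair close if its separation $|x|$ is less than $c/3$. Close pairs are disjoint, and every other body is at least $2c/3$ from both members. So the perturbing acceleration of a close pair is $O(|x|)$.

When a pair becomes close, its Kepler energy $h$ is at least $-3\kappa/c$. While $h<0$ we have $|\dot x|^2\le2\kappa/|x|$, so $\dot h=O(|x|^{1/2})$. Hence the energies of close pairs are bounded below on $[0,t^*)$. Conservation of $H$ then bounds them above. It also bounds the velocities of their centers of mass and of the remaining bodies.

For close pairs $x\cdot\dot x$ is now bounded. So $\frac{d}{dt}|q|^2=O(1+|q|)$, and $q$ is bounded. The states satisfying all these bounds form a relatively compact subset of $P$. Therefore the orbit continues beyond $t^*$.
\end{proof}

\subsection{The exponent cannot be improved}
The Poincar\'e map between two collision-free sections does not depend on the time parameter or on the coordinates used near collision. It therefore limits the smoothness of every regularization which continues isolated binary collisions in the usual way.

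\begin{theorem}\label{th_sharp}
Let $N\ge4$, $h\in\R$ and $\mu\in\Lambda^2\R^d$, with arbitrary positive masses.

If $\mu$ has rank at most $2(N-3)$, as it always does for $d\le3$, then the level $\{H=h,J=\mu\}$ has a Poincar\'e map which is not $C^{2,\alpha}$ for any $\alpha>2/3$. More precisely, there are an analytic curve of collision-free initial states in this level, and a rotation-invariant analytic function on a rotation-invariant outgoing section, such that the value of the function is not $C^{2,\alpha}$ along the curve.

If $\mu$ has larger rank, then the level contains no simultaneous collision, and the Poincar\'e maps along its orbits are analytic.
\end{theorem}
\begin{proof}
At a collision of two or more pairs, $J$ is the angular momentum of at most $N-2$ point masses about their center of mass. Its rank is at most $2(N-3)$. This proves the last statement.

Conversely, write $\mu=\sum_{i=1}^{n}\alpha_i\wedge\beta_i$ with $n\le N-3$. Merge two disjoint pairs, and place the resulting $N-2$ masses at distinct points whose differences span a space containing the $\alpha_i$. Their velocities can then be chosen to give $J=\mu$. Let $\Gamma$ be the vector joining the two merged pairs. Take $e_1=e_2=\Gamma/|\Gamma|$, and choose $h_1,h_2$ so that $H=h$. This defines a collision point $z^*$ with $k=2$.

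Let $\lambda(s)$ be obtained from $z^-$ by adding $s$ to $\tau_1$ and adjusting $h_1$ to keep $H=h$. This is an analytic curve with $|\lambda'|\le C$, because $\p H/\p h_1=\bar m_1\dot\tau_1$ and $\p H/\p\tau_1=-\bar m_1\dot h_1$. In Kepler coordinates $J$ does not depend on $\tau_1$ or $h_1$, so $J=\mu$ along the curve. Let $\Phi(s)$ be the value of $h_1$ when the orbit of $\lambda(s)$ reaches the section $\tau_1=\e/2$. Both $h_1$ and $\tau_1$ are rotation-invariant.

Define $\Phi_\nu$ in the same way for $Z^\nu$, and apply Section~\ref{sec_passage} to this one-parameter family. By (\ref{eq_Dt}), $D_1t=-1+O(\e)$ and $D_2t=O(\e)$. Hence
$$D_1\tau_2=\dot\tau_2(D_1t-D_2t)=-1+O(\e).$$
The $h_1$ component of $G_1$ differs from $\dot h_1=\bar m_1^{-1}\p_{\tau_1}U'$ by an element of $\cS_1^4$. Integrating (\ref{eq_key}) up to the section and using (\ref{eq_Y3}), we get
\begin{equation}\label{eq_Phi}
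\Phi_\nu'''(s)=\frac1{\bar m_1}\int\p_{\tau_1}^2\p_{\tau_2}^2U'\,dt+O(\e|\delta|^{-1/3})+O_\e(1),\qquad\delta=t_1-t_2 .
\end{equation}
Here $U'$ is evaluated at $X_1^\nu,X_2^\nu$. The lowest order term of $U'$ involving both $x_1$ and $x_2$ is
$$Q(x_1,x_2)=\tfrac14\bar m_1\bar m_2\,\bigl(d^4|\Gamma|^{-1}\bigr)(x_1,x_1,x_2,x_2).$$
At $z^*$ we have $Q(e_1,e_2)=6\bar m_1\bar m_2|\Gamma|^{-5}>0$. The higher order terms contribute $O(w)$ to the integrand.

Let $s_0>0$ be small and $s\in[s_0,2s_0]$. Take $\nu\le s_0$ so small that the smoothed and true solutions differ by at most $s_0^2$. Then $|\delta|\asymp s_0$, by (\ref{eq_Dt}). Substitute $t=t_2+\theta\delta$, and let $s_0\to0$ with $\theta\ne0,1$ fixed. By the Lipschitz estimate, $z=z^*+O(s_0)$. So $\ell_j$ and $\nu$ are $O(s_0)$, while $|\sigma_j|\asymp s_0^{1/3}$. The cutoff is therefore inactive, and (\ref{eq_kepler}) gives
$$r_j\sim(9\kappa_j/2)^{1/3}|\tau_j|^{2/3},\qquad \p_\tau^2(X_j\otimes X_j)=\frac{2\kappa_j}{r_j}\bigl(e_j\otimes e_j+o(1)\bigr).$$
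Also $\tau_1\sim(\theta-1)\delta$ and $\tau_2\sim\theta\delta$. The integrand in (\ref{eq_Phi}) is $O(\rho_1^{-2}\rho_2^{-2})$, so dominated convergence applies. The first term of (\ref{eq_Phi}) is thus $(\gamma+o(1))|\delta|^{-1/3}$, where
$$\gamma=\frac{Q(e_1,e_2)}{\bar m_1}\prod_{j=1}^2\frac{2\kappa_j}{(9\kappa_j/2)^{1/3}}\int_\R|\theta|^{-2/3}|\theta-1|^{-2/3}\,d\theta>0 .$$

The constant $\gamma$ does not depend on $\e$. Fix $\e$ so small that the second term of (\ref{eq_Phi}) is at most $\frac12\gamma|\delta|^{-1/3}$. Then $\Phi_\nu'''\ge cs_0^{-1/3}$ on $[s_0,2s_0]$ for all small $s_0$, with $c>0$ independent of $s_0$ and $\nu$. Integrate, and let $\nu\to0$, using the convergence in $C^2$. We obtain
$$\Phi''(2s_0)-\Phi''(s_0)\ge cs_0^{2/3}.$$
So $\Phi$ is not $C^{2,\alpha}$ near $0$ for any $\alpha>2/3$.
\end{proof}

For small $s\ne0$ we have $t_1\ne t_2$, so the orbits used in this proof have at most isolated binary collisions. The conclusion therefore does not depend on how the simultaneous collision itself is continued.

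\section{Blowing Up Multiple Collisions}\label{sec_blowup}

Let $\fP$ be the set of partitions of $\{1,\dots,N\}$ which have a block with at least three elements. For any partition $\cC$, let $\Delta_\cC\subset E$ be the subspace where the bodies in each block coincide. We will attach one boundary face for each $\cC\in\fP$. Corners appear because a collapsing cluster may contain a much smaller one.

\subsection{Nested scales}
A \emph{chain} is a sequence $\fc=(\cC_1,\dots,\cC_n)$ in $\fP$, with $n\ge0$, in which each partition strictly refines the one before. Let $\cC_0$ be the partition with one block, which may equal $\cC_1$. Let $\cC_{n+1}$ be the partition into singletons. Then $E=E_0\oplus\dots\oplus E_n$, where $E_l$ is the orthogonal complement of $\Delta_{\cC_l}$ in $\Delta_{\cC_{l+1}}$. Let $\pi_l$ be the projection onto $E_l$.

The \emph{level} of a pair of bodies is the largest $m$ such that they lie in one block of $\cC_m$. Let $U_m$ be the part of $U$ coming from pairs of level $m$.

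Introduce parameters $b_1,\dots,b_n$, and put $R_0=1$ and $R_l=(b_1\cdots b_l)^2$. For $\xi_l,\eta_l\in E_l$ set
$$q=\sum_lR_l\,\xi_l,\qquad v=\sum_lR_l^{-1/2}\eta_l,\qquad q^{(m)}=\sum_{l\ge m}\frac{R_l}{R_m}\xi_l .$$
We have $\nabla U_m(q)=R_m^{-2}\nabla U_m(q^{(m)})$, and this vector lies in $E_m\oplus\dots\oplus E_n$. So with ${}'=R_n^{3/2}\,d/dt$, Newton's equations become $b'=0$ and
\begin{equation}\label{eq_blown}
\xi_l'=\Bigl(\frac{R_n}{R_l}\Bigr)^{3/2}\eta_l,\qquad
\eta_l'=\sum_{m\le l}\Bigl(\frac{R_n}{R_m}\Bigr)^{3/2}\Bigl(\frac{R_l}{R_m}\Bigr)^{1/2}\pi_l\nabla U_m(q^{(m)}).
\end{equation}
All the ratios here are monomials in the $b_l$. We consider (\ref{eq_blown}) for $b\in[0,\infty)^n$, on the open set where:
\begin{enumerate}
\item[(A)] for $m<n$, no pair of level $m$ coincides in $q^{(m)}$;
\item[(B)] $\xi_n\notin\Delta_\cC$ for every $\cC\in\fP$ which refines or equals $\cC_n$.
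\end{enumerate}

The only singularities on this set are collisions of disjoint pairs of level $n$. Near them the system has the form (\ref{eq_system}), with $b$ included in $y$. When all $b_l>0$ it is a linear rescaling of Newton's equations, so it satisfies (\ref{eq_tidal}). By continuity it satisfies (\ref{eq_tidal}) for all $b$.

We can therefore adjoin the binary collisions and use the flow atlas, exactly as in Section~\ref{sec_phase}. This gives a $C^{8/3}$ manifold with corners $W_\fc$, carrying a $C^{8/3}$ local flow which preserves $b$. For the empty chain, $W_\fc=P$.

The parameters are redundant. The group $(\R^+)^n$ acts on $W_\fc$ by
$$\xi_l\mapsto c_l\xi_l,\qquad\eta_l\mapsto c_l^{-1/2}\eta_l,\qquad b_l\mapsto(c_{l-1}/c_l)^{1/2}b_l,\qquad c_0=1 .$$
This action fixes $(q,v)$ and takes orbits to orbits, multiplying their time by $c_n^{3/2}$. As in Theorem~\ref{th_P}, it is $C^{8/3}$. It multiplies $|q^{(l)}|$ by $c_l$, and these norms are nonzero for $l\ge1$ by (A) and (B). So the action is free and proper, and
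$$M_\fc=W_\fc/(\R^+)^n$$
is a $C^{8/3}$ manifold with corners of dimension $2d(N-1)$.

\subsection{Gluing}
Where $b_l>0$ we can use the action to set $b_l=1$. Combine $\xi_{l-1}+\xi_l$ into a single variable, and likewise $\eta_{l-1}+\eta_l$. Then (\ref{eq_blown}) becomes the system for the chain $\fc'$ with $\cC_l$ deleted. The remaining subgroup $\{c_{l-1}=c_l\}$ is the group of $\fc'$.

Conditions (A) and (B) for $\fc$ imply those for $\fc'$. This is immediate for $l<n$. For $l=n$, a partition refining $\cC_{n-1}$ either joins a pair of level $n-1$, in which case (A) applies, or refines $\cC_n$, in which case (B) applies. So $M_\fc\cap\{b_l>0\}$ is identified with an open subset of $M_{\fc'}$. The identification respects the flows, and hence the flow atlases. Successive deletions commute.

Each point thus has a \emph{minimal chain}, obtained by deleting all $\cC_l$ with $b_l>0$. Let $M$ be the union of the finitely many $M_\fc$, where two points are identified if they have the same minimal chain and the same image in its chart. Each $M_\fc$ injects into $M$, the overlaps are open, and the transition maps are $C^{8/3}$.

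\begin{lemma}
$M$ is Hausdorff.
\end{lemma}
\begin{proof}
For $\cC\in\fP$, let $\pi^\cC$ be the projection onto $\Delta_\cC^\perp$. In the chart of $\fc$, let $m\le n$ be the largest index such that $\cC$ refines or equals $\cC_m$. Then $\pi^\cC q=R_m\pi^\cC q^{(m)}$, and $\pi^\cC q^{(m)}\ne0$ by (A) or (B). So $q$ and all the directions $\pi^\cC q/|\pi^\cC q|$ extend continuously to $M$.

These data determine the minimal chain. Indeed, when $b=0$ we have $q=\xi_0$, and the direction belonging to $\cC_l$ is that of $\xi_l$. For $l<n$, the partition $\cC_{l+1}$ is found by splitting the blocks of $\cC_l$ according to the coincidences in $\xi_l$. By (B), the process stops exactly when the result leaves $\fP$.

So two points are either separated by continuous functions or lie in a common $M_\fc$, which is Hausdorff.
\end{proof}

The interior of $M$ is $P$. For each $\cC\in\fP$ there is a boundary face $F_\cC$, given by $b_l=0$ in the charts with $\cC_l=\cC$.

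\subsection{The complete flow}

\begin{theorem}\label{th_main}
Let $N\ge3$ and $d\ge1$, with arbitrary positive masses. There is a complete $C^{8/3}$ flow on the manifold with corners $M$, commuting with $O(d)$ and preserving every face, with the following properties.
\begin{enumerate}
\item On the interior $P$ it is the regularized Newtonian flow with a new time $\theta$, where $dt/d\theta=f>0$. Thus orbits pass through all binary collisions, simultaneous or not, in finite time.
\item Near each boundary point, $f$ is comparable to $(\diam_3q)^{3/2}$.
\item On the interior of $F_\cC$, the positions and velocities of the centers of mass of the blocks are constant. Up to a time change, the blocks move as isolated regularized Newtonian systems, modulo a common scaling.
\item The closure $M_h$ of each energy level $\{H=h\}\subset P$ is an invariant hypersurface, transverse to all boundary strata.
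\end{enumerate}
If $N=3$, then $M$ is an analytic manifold with boundary and the flow is analytic.
\end{theorem}
\begin{proof}
Call a positive function $f$ on an open subset of $P$ \emph{admissible} if, in each chart, $g=f/R_n^{3/2}$ extends to a positive $C^{8/3}$ function on the corresponding open subset of $W_\fc$. The identifications used in the gluing preserve $R_n$, so this condition is consistent between charts. Admissible functions exist near every point of $M$: put $g=1$ on a local slice, and extend by $g(c\cdot z)=c_n^{3/2}g(z)$. A partition of unity gives a global one. Averaging makes it $O(d)$-invariant.

Multiply (\ref{eq_blown}) by $g$. The resulting flow is $C^{8/3}$, since the new time is the integral of $1/g$ along the old flow. It commutes with $(\R^+)^n$, so it descends to $M_\fc$. These flows agree on overlaps and define a local flow on $M$. Let $V$ be its generator.

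Choose a proper $C^1$ function $p:M\to[0,\infty)$, and an invariant positive $C^{8/3}$ function $\beta$ on $M$ with $\beta|Vp|\le1$. Along the orbits of $\beta V$, the function $p$ stays bounded for finite times. So $\beta V$ is complete. Replacing $f$ by the admissible function $\beta f$ gives the required flow, and proves (1).

Near a point with $b=0$, three bodies in a block of $\cC_n$ have diameter comparable to $R_n$, by (B). Any other three have diameter at least a constant times $R_n$, by (A). This proves (2). At $b=0$, equations (\ref{eq_blown}) say that $\xi_l,\eta_l$ are constant for $l<n$ and that $\xi_n''=\nabla U_n(\xi_n)$. Taking $n=1$ gives (3).

For (4), the energy level is the zero set of
\begin{equation}\label{eq_energy}
\hat H=R_n(H-h)=\sum_l\frac{R_n}{R_l}\Bigl(\tfrac12|\eta_l|^2-U_l(q^{(l)})\Bigr)-hR_n .
\end{equation}
This is a continuous first integral on $W_\fc$, analytic in each flow chart, and its zero set is invariant under $(\R^+)^n$. Work in the minimal chain of a point, so that $b=0$. By flowing, we may assume there is no binary collision. There $\hat H=\frac12|\eta_n|^2-U_n(\xi_n)$, which has no critical points, by homogeneity. When $n=0$ the same holds with $h$ subtracted. This proves (4).

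For $N=3$, the set $\fP$ has one element and $M=([0,\infty)\times P)/\R^+$, with $P$ analytic. We use the theorem that analytic functions on a second countable analytic manifold are dense in the strong $C^1$ topology \cite{Grauert}, \cite[Chapter~2]{Hirsch}. Approximate a smooth, positive, $O(d)$-invariant function of scaling degree one on $P$ by an analytic function, and average over $O(d)$. For a close approximation, the unit level $S$ of the result is an invariant analytic cross-section to the scalings. So $M=[0,\infty)\times S$.

Take $g=1$ on $M$, regarded as this slice. Then $V$ projects to an analytic field on $S$, and $b_1$ satisfies a linear equation along its orbits. By the same approximation theorem, there is a positive invariant analytic $\beta$ on $S$ which makes the projected field complete. Then $\beta V$ is complete and analytic.
\end{proof}

\begin{remark}
Collision orbits do approach the new faces. Suppose a solution of Newton's equations tends, as $t\to t^*$, to a configuration whose coincidence partition is $\cC\in\fP$. By Sperling's asymptotics \cite{Sperling} (see also \cite{DQ}), distances within the blocks are comparable to $(t^*-t)^{2/3}$. Relative velocities within the blocks are $O((t^*-t)^{-1/3})$, and the velocities of their centers of mass converge. Taking $b_1=(t^*-t)^{1/3}$ in the chart of $(\cC)$ shows that the orbit has a nonempty compact $\omega$-limit set in $F_\cC$. Non-collision singularities are only pushed to infinite time; no limit set is claimed for them.
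\end{remark}

\begin{remark}
One can gain smoothness by giving up the passage through simultaneous collisions. Enlarge $\fP$ to the set of all partitions with at most $N-2$ blocks. The construction is unchanged, but (B) now allows only one colliding pair, so only the analytic case of Theorem~\ref{th_local} is used. For all $N$ and $d$ this gives a complete $C^\infty$ flow on an analytic manifold with corners, with isolated binary collisions regularized and all other collisions blown up.
\end{remark}

\section{Reduction by Rotations}

Let $M(h,\mu)$ be the closure in $M$ of the level $\{H=h,J=\mu\}\subset P$, divided by the stabilizer of $\mu$ in $SO(d)$. It is a locally compact Hausdorff space, and Theorem~\ref{th_main} gives a complete flow on it.

\begin{theorem}\label{th_reduced}
Suppose that $d=2$, or that $d=3$ and $\mu\ne0$. Suppose also that no relative equilibrium has energy $h$ and angular momentum $\mu$. Then $M(h,\mu)$ is a manifold with corners, of dimension $4N-7$ if $d=2$ and $6N-11$ if $d=3$. It carries a complete flow representing the $N$-body problem reduced by translations and rotations, with all binary collisions regularized and all other collisions blown up. The manifold and the flow are $C^{8/3}$, and they are analytic if $N=3$.
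\end{theorem}
\begin{proof}
We show that the defining equations are independent on each stratum, and that the group acts freely. By flowing, we need only consider points without binary collisions.

In the interior, $SO(2)$ acts freely because $q\ne0$. A state fixed by a nontrivial element of $SO(3)$ has all its positions and velocities on an axis, so $J=0$. In both cases, then, the action is free on the level and $J$ is a submersion there. If $dH$ were a combination of the components of $dJ$, the state would be a relative equilibrium.

At a boundary point use the minimal chain, so that $b=0$. In its chart,
$$J=\sum_{l=0}^n b_1\cdots b_l\,J(\xi_l,\eta_l).$$
If $\cC_1\ne\cC_0$, then $\xi_0\ne0$, and $J=J(\xi_0,\eta_0)$ on the stratum. The preceding argument applies to $(\xi_0,\eta_0)$. On the stratum, the function $\hat H$ of (\ref{eq_energy}) depends only on $(\xi_n,\eta_n)$ and has no critical points. So the equations are independent and the action is free.

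If $\cC_1=\cC_0$, then $E_0=0$ and $J$ is divisible by $b_1$. Such a point can lie in the closure only if $\mu=0$, and then $d=2$. We use the equation $J/b_1=0$, which on the stratum reads $J(\xi_1,\eta_1)=0$, with $\xi_1\ne0$. For $n\ge2$ it is independent of $\hat H=0$ as before. For $n=1$ it is independent because relative equilibria have negative energy. The action is free because $\xi_1\ne0$.

So the closure of the level is a submanifold transverse to all strata, and the circle group acts freely on it. The quotient has dimension $2d(N-1)-1-\frac12d(d-1)-1$, which gives the stated values.
\end{proof}

For $N=3$ and $d=2$ this is a complete analytic flow in dimension five, as in \cite{MM}, here without passing to a branched cover. For $N\ge4$, Theorem~\ref{th_sharp} applies to each of these reduced flows, so none of them can be made smoother than $C^{8/3}$.

\begin{thebibliography}{99}

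\bibitem{DD1} N. Duignan and H. R. Dullin, \emph{On the $C^{8/3}$-regularisation of simultaneous binary collisions in the collinear 4-body problem}, J. Differential Equations \textbf{269} (2020); arXiv:1908.05576.

\bibitem{DD2} N. Duignan and H. R. Dullin, \emph{On the $C^{8/3}$-regularisation of simultaneous binary collisions in the planar 4-body problem}, Nonlinearity \textbf{34} (2021); arXiv:2103.13004.

\bibitem{DQ} N. Duignan and M. Quaschner, \emph{Blow-up, asymptotics, and improbability of collision singularities in the $n$-body problem}, arXiv:2609.00793.

\bibitem{ElBialy} M. S. ElBialy, \emph{On simultaneous binary collisions in the planar $n$-body problem}, Z. Angew. Math. Phys. \textbf{44} (1993).

\bibitem{Grauert} H. Grauert, \emph{On Levi's problem and the imbedding of real-analytic manifolds}, Ann. of Math. \textbf{68} (1958), 460--472.

\bibitem{Heggie} D. C. Heggie, \emph{A global regularisation of the gravitational $N$-body problem}, Celestial Mech. \textbf{10} (1974), 217--241.

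\bibitem{Hirsch} M. W. Hirsch, \emph{Differential Topology}, Springer, 1976.

\bibitem{Knauf} A. Knauf, \emph{The $n$-centre problem of celestial mechanics for large energies}, J. Eur. Math. Soc. \textbf{4} (2002), 1--114.

\bibitem{KM} A. Knauf and R. Montgomery, \emph{Compactification of the energy surfaces for $n$ bodies}, arXiv:2307.03837.

\bibitem{LC} T. Levi-Civita, \emph{Sur la r\'egularisation du probl\`eme des trois corps}, Acta Math. \textbf{42} (1920), 99--144.

\bibitem{MS1} R. Mart\'inez and C. Sim\'o, \emph{Simultaneous binary collisions in the planar four-body problem}, Nonlinearity \textbf{12} (1999), 903--930.

\bibitem{MS2} R. Mart\'inez and C. Sim\'o, \emph{The degree of differentiability of the regularization of simultaneous binary collisions in some $N$-body problems}, Nonlinearity \textbf{13} (2000), 2107--2130.

\bibitem{McGehee} R. McGehee, \emph{Triple collision in the collinear three-body problem}, Invent. Math. \textbf{27} (1974), 191--227.

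\bibitem{MM} R. Moeckel and R. Montgomery, \emph{Symmetric regularization, reduction and blow-up of the planar three-body problem}, Pacific J. Math. \textbf{262} (2013), 129--189; arXiv:1202.0972.

\bibitem{Moser} J. Moser, \emph{Regularization of Kepler's problem and the averaging method on a manifold}, Comm. Pure Appl. Math. \textbf{23} (1970), 609--636.

\bibitem{SL} C. Sim\'o and E. A. Lacomba, \emph{Regularization of simultaneous binary collisions in the $n$-body problem}, J. Differential Equations \textbf{98} (1992), 241--259.

\bibitem{Sperling} H. J. Sperling, \emph{On the real singularities of the $N$-body problem}, J. Reine Angew. Math. \textbf{245} (1970), 15--40.

\end{thebibliography}

\end{document}
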